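\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{Remark}[theo]{Remark}

\begin{document}
\title{Flexibility of Steady Quasi-Einstein Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Steady quasi-Einstein metrics are the bases of Ricci flat warped products. We show that the product of a linearly unstable Ricci flat manifold of bounded geometry with $\R^k$, $k\ge 6$, has infinitely many independent Ricci flat deformations that decay at infinity. This gives infinite dimensional moduli of steady quasi-Einstein metrics on $\R^n$, $n\ge 8$. It also gives infinite dimensional moduli of Ricci flat metrics with Euclidean volume growth and a fixed tangent cone, including metrics with neither special holonomy nor Killing fields. In dimension three we construct periodic quasi-Einstein metrics, which proves that nonuniform black strings exist.
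\end{abstract}
\maketitle

\section{Introduction}

A basic question about Einstein metrics is how many there are, and warped products are a natural place to test it. A triple $(M^n,g,f)$ is $m$-quasi-Einstein if
\be \label{sol}
\Ric+\Hess f-\frac1m\, df\otimes df=\lambda g
\ee
for a constant $\lambda$. For $m=\infty$ these are the gradient Ricci solitons. For an integer $m\ge2$, which we assume throughout, they are the bases of Einstein warped products with $m$-dimensional fiber \cite{KK}. We call the triple steady if $\lambda=0$.

Case, Shu and Wei \cite{CSW} found that \eqref{sol} is rigid in several situations: compact solutions in dimension two are trivial, and K\"ahler solutions split off all but two dimensions. Compact steady solutions are trivial in every dimension \cite{KK}. There are complete noncompact ones, such as the bases of the Schwarzschild metrics and of B\"ohm's metrics \cite{Bohm98,Bohm99}. These come from ordinary differential equations and depend on finitely many parameters. We show that in general no finite number of parameters suffices, even after the geometry at infinity is fixed.

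A metric $g$ is \emph{asymptotic} to $g_0$ if $g-g_0$ and its first two $g_0$-covariant derivatives tend to zero at infinity. Asymptotic metrics have the same tangent cones at infinity. We say that a complete Ricci flat metric $g_0$ has \emph{infinite dimensional moduli} if, for every $\nu$ and arbitrarily $C^2$-close to $g_0$, there is a smooth $\nu$-parameter family of complete Ricci flat metrics asymptotic to $g_0$, no two of which are homothetic.

\begin{theo}\label{QE}
For every $m\ge2$ and $n\ge8$ there is a complete steady $m$-quasi-Einstein metric on $\R^n$ whose warped product $\R^n\times S^m$ has infinite dimensional moduli. The families can be chosen to consist of warped products over $\R^n$ with holonomy $SO(n+m)$. In particular their bases are pairwise inequivalent complete solutions of \eqref{sol}.
\end{theo}

The cause is instability, and the mechanism is not special to warped products. On a Ricci flat manifold let $P=\nabla^*\nabla-2\mathring R$ be the Lichnerowicz operator on symmetric $2$-tensors. The manifold is \emph{unstable} if $\int\langle Ph,h\rangle<0$ for some compactly supported $h$. Bounded geometry means bounded curvature and positive injectivity radius.

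\begin{theo}\label{main}
Let $N$ be a complete unstable Ricci flat manifold of bounded geometry. Then $N\times\R^k$ has infinite dimensional moduli for every $k\ge6$.
\end{theo}

The theorem applies to manifolds with Euclidean volume growth, and there are enough deformations to break every continuous symmetry.

\begin{theo}\label{EVG}
a) For every $D\ge11$, $S^2\times\R^{D-2}$ carries a complete Ricci flat metric with Euclidean volume growth and infinite dimensional moduli. The families can be chosen with holonomy $SO(D)$.

b) For every $D\ge16$ the same holds on $S^2\times S^2\times\R^{D-4}$, and the families can be chosen with holonomy $SO(D)$ and no nonzero Killing field.
\end{theo}

Hyperk\"ahler metrics depending on infinitely many parameters were found in \cite{AKL}, but they have infinite topological type and smaller volume growth. With Euclidean volume growth and a fixed singular tangent cone, there are uniqueness theorems \cite{Sz} and finite dimensional families \cite{Chiu} of Calabi--Yau metrics. We know of no earlier infinite dimensional family in this setting. Nor do we know of an earlier complete Ricci flat manifold with full holonomy and no Killing field.

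In dimension three, Lai \cite{Lai} constructed steady solitons which neither split nor are rotationally symmetric. We prove that this also happens for finite $m$, although the examples look quite different.

\begin{theo}\label{dim3}
For every $m\ge2$ there is a curve of complete steady $m$-quasi-Einstein metrics on $\R^3$ with the following properties. Each is invariant under the rotations about an axis and under a discrete group of translations along it, $f$ is not constant on the axis, and the warped product has holonomy $SO(m+3)$.
\end{theo}

In Lorentzian signature these are the nonuniform black strings. They were suggested by the instability found by Gregory and Laflamme \cite{GL}, and were computed perturbatively by Gubser \cite{Gubser} and numerically by Wiseman \cite{Wiseman}. The linear instability in five dimensions is proved in \cite{Col}. We are not aware of a previous existence proof for the nonlinear solutions.

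Let us indicate the method and its sources. If $Pe=-\kappa^2e$ on $N$, then $w(y)e$ solves the linearized Einstein equation on $N\times\R^k$ whenever $\Delta w+\kappa^2w=0$. For $k=1$ this leads to a bifurcation problem, as in the work just cited and in Dancer's work on semilinear equations \cite{Dancer}. For large $k$ the Helmholtz equation has an infinite dimensional space of decaying solutions. Guti\'errez \cite{Gut} perturbed such solutions to solutions of a nonlinear scalar equation by a fixed point argument, and we follow her scheme. The difficulty is that we know nothing about the rest of the spectrum of $P$. In the examples of Theorem~\ref{EVG} it accumulates at zero from both sides. We avoid it by using the inequality of Kenig, Ruiz and Sogge \cite{KRS}, which is uniform in the spectral parameter, in a norm that is $L^2$ along $N$. Mixed norms of this kind are used for the Schr\"odinger equation on products in \cite{TV}.

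Our constructions are perturbative and noncompact, so they say nothing about the compact three dimensional problem raised in \cite{CSW}. The bound $k\ge6$ is what the quadratic nonlinearity requires in our argument, and we do not know the optimal value.

\section{Ricci Flat Warped Products}\label{warped}

In this section we describe the metrics to be deformed and study $P$ on them.

Put $u=e^{-f/m}$. The metric $g+u^2g_{S^m}$ on $M\times S^m$ is Ricci flat exactly when
\be\label{sol-u}
\Ric=\frac mu\,\Hess\,u,\qquad u\Delta u+(m-1)|\nabla u|^2=m-1 .
\ee
The first equation is \eqref{sol} with $\lambda=0$, and the second fixes the additive constant in $f$. Hence, if two solutions of \eqref{sol-u} agree up to a diffeomorphism, a rescaling of $g$ and a shift of $f$, their warped products are homothetic. Note also that every $O(m+1)$-invariant metric on $M\times S^m$ is a warped product.

Let $N_{l,m}=\R^{l+1}\times S^m$, $d=l+m+1$ and $G=O(l+1)\times O(m+1)$. There is a complete $G$-invariant Ricci flat metric
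\[
g_N=dr^2+a(r)^2g_{S^l}+u(r)^2g_{S^m},\qquad a(0)=0,\quad u(0)=1 .
\]
For $l=1$ it is the Schwarzschild metric
\[
g_N=V^{-1}du^2+Vd\tau^2+u^2g_{S^m},\qquad V=1-u^{1-m},
\]
where $\tau$ has period $4\pi/(m-1)$. Its curvature and all derivatives of its curvature are $O(u^{-m-1})$. For $l\ge2$ it is due to B\"ohm \cite{Bohm98,Bohm99}, who showed that it converges at infinity to the Ricci flat cone over the product Einstein metric on $S^l\times S^m$. In both cases $N_{l,m}$ has bounded geometry, it is not flat, and its curvature tends to zero at infinity.

A $G$-invariant symmetric tensor has the form $h=\diag(h_0,h_1,h_2)$, where the $h_i(r)$ are its eigenvalues on $\partial_r$, $TS^l$ and $TS^m$. If $K_{ij}$ are the sectional curvatures of an adapted frame and $h_{ii}$ the diagonal entries, then
\be\label{energy}
\begin{split}
|\nabla h|^2&=h_0'^2+lh_1'^2+mh_2'^2+2l\frac{a'^2}{a^2}(h_0-h_1)^2+2m\frac{u'^2}{u^2}(h_0-h_2)^2,\\
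\langle\mathring Rh,h\rangle&=\sum_{i\ne j}K_{ij}h_{ii}h_{jj}.
\end{split}
\ee
The following instabilities are well known, see \cite{GPY,HHS}. We include the computation.

\begin{lem}\label{unstable}
If $l=1$, or if $l\ge2$ and $l+m\le8$, the bottom of the spectrum of $P$ on $G$-invariant tensors is a negative eigenvalue $-\kappa^2$.
\end{lem}

\begin{proof}
The curvature tends to zero, so the negative spectrum is discrete. It suffices to find an invariant $h\in H^1$ with $\int|\nabla h|^2-2\langle\mathring Rh,h\rangle<0$.

For $l=1$ take $h=\chi\,\diag(m,m,-2)$. Since $\mathring Rg_N=0$ and planes tangent to $S^m$ have curvature $u^{-m-1}$, we have $\langle\mathring Rh,h\rangle=(m+2)^2m(m-1)u^{-m-1}\chi^2$. So the integral is a positive multiple of
\[
\int_1^\infty\Big(\frac{V\chi_u^2}{m+2}+\frac{V\chi^2}{u^2}-\frac{(m-1)\chi^2}{u^{m+1}}\Big)u^m\,du .
\]
For $\chi=u^{-m-2}$ this equals $-\frac{m-1}{(m+2)(m+5)}$.

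For $l\ge2$ take $h=\chi\,\diag(0,m,-l)$. On the cone $\langle\mathring Rh,h\rangle=(d-1)|h|^2/r^2$, and the integral is a positive multiple of
\[
\int_0^\infty\Big(\chi'^2-\frac{2(d-2)}{r^2}\chi^2\Big)r^{d-1}dr .
\]
For $d\le9$ the number $2(d-2)$ exceeds the Hardy constant $(d-2)^2/4$. So the integral is negative for some $\chi\in C_0^\infty(0,\infty)$. A large dilation of $\chi$ then works on $N_{l,m}$.
\end{proof}

On a Ricci flat manifold the trace and the divergence intertwine $P$ with $\nabla^*\nabla$. Suppose $Ph=\mu h$ with $\mu\le0$, and $h,\nabla h\to0$ at infinity. Then $|\mathrm{tr}\,h|^2$ and $|\mathrm{div}\,h|^2$ are subharmonic and tend to zero, so $h$ is trace free and divergence free (TT).

\begin{lem}\label{ode}
A nonzero $G$-invariant TT solution of $Ph=\mu h$ on $N_{l,m}$ is invertible at $r=0$. For each $\mu$ these solutions form a space of dimension at most one.
\end{lem}

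\begin{proof}
At $r=0$ we have $h_0=h_1$ and $(l+1)h_0+mh_2=0$. So it suffices to show that $h(0)=0$ implies $h=0$. Let $\omega(r)=\sup_{[0,r]}|h|$. By \eqref{energy} the last component of the equation reads $(a^lu^mh_2')'=O(a^l\omega)$ near $r=0$. Hence $|h_2|\le Cr^2\omega$. Eliminating $h_1$ from $\mathrm{div}\,h=0$ by the trace condition gives
\[
h_0'+(l+1)\frac{a'}{a}h_0=-m\frac{a'}{a}h_2-m\frac{u'}{u}(h_0-h_2),
\]
so $|h_0|\le Cr\omega$. Therefore $\omega\le Cr\omega$, and $h$ vanishes near $r=0$. By uniqueness for ordinary differential equations it vanishes everywhere.
\end{proof}

\begin{coro}\label{spec}
a) The eigenvalue in Lemma~\ref{unstable} is simple among invariant tensors, and its eigentensor $e$ is invertible at $r=0$.

b) On $N_{1,m}$, an invariant solution of $Ph=0$ with $h,\nabla h\to0$ at infinity is zero.
\end{coro}

\begin{proof}
Part a) is immediate. For b), let $\varphi$ be a smooth radial solution of $\Delta\varphi=m+2$, so that $V\varphi_u=\frac{m+2}{m+1}(u-u^{-m})$. Then $g_N-\Hess\,\varphi$ is TT and is annihilated by $P$. Its eigenvalue on $\partial_\tau$ is $1-\frac12V_u\varphi_u$, which tends to $1$. By Lemma~\ref{ode}, $h$ is a multiple of this tensor, and the multiple must be zero.
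\end{proof}

\section{Formulas and Estimates on Products}\label{formula}

Let $(N,g_N)$ be complete and Ricci flat with bounded geometry. Then all derivatives of its curvature are bounded. Let $E=N\times\R^k$, with points $(x,y)$, metric $g_0=g_N+dy^2$ and dimension $D$. We write $\partial_i$ for the coordinate fields of $\R^k$ and $X,Y,Z$ for vectors tangent to $N$. A symmetric tensor on $E$ is a $y$-dependent section of
\[
S^2T^*N\oplus(T^*N\otimes\R^k)\oplus S^2\R^k .
\]
Let $\cH$ be the space of $L^2$ sections of this bundle over $N$. The Lichnerowicz operator of $g_0$ is
\[
\widetilde P=A-\Delta_y,\qquad A=P\oplus\nabla^*\nabla\oplus\nabla^*\nabla ,
\]
and $A$ is self-adjoint and bounded below on $\cH$.

For $g=g_0+h$ let $W^c=g^{ab}(\Gamma(g)-\Gamma(g_0))^c_{ab}$ be the DeTurck field. By \cite[Lemma 2.1]{Shi},
\be\label{gauge}
2\Ric(g)-L_Wg=\widetilde Ph-Q(h),
\ee
\be\label{Q}
Q(h)=\nabla_a\big((g^{ab}-g_0^{ab})\nabla_bh\big)+\nabla h*\nabla h+\Rm*h*h .
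\ee
Here $\nabla$ and $\Rm$ belong to $g_0$, and $*$ is a contraction whose coefficients are convergent power series in $h$. The gauge term is removed by the maximum principle, as in \cite{FLW}.

\begin{lem}\label{W}
If $2\Ric(g)=L_Wg$ on a connected noncompact manifold and $|W|\to0$ at infinity, then $W=0$. So $g$ is Ricci flat.
\end{lem}

\begin{proof}
The contracted Bianchi identity gives $\Delta W+\Ric(W)=0$, and the equation gives $2\Ric(W,W)=W(|W|^2)$. Hence $\Delta|W|^2+W(|W|^2)=2|\nabla W|^2\ge0$. The strong maximum principle applies.
\end{proof}

Call a symmetric tensor $v$ \emph{tangential} if $v(\partial_i,\cdot)=0$ for all $i$. Let $R'[v]$ be the first variation of the curvature tensor of $g_0$ in the direction $v$. For tangential $v$ the usual formula gives
\be\label{dR}
\begin{split}
R'[v](\partial_i,X,\partial_j,Y)&=-\tfrac12(\partial_i\partial_jv)(X,Y),\qquad R'[v](\partial_i,X,\partial_j,\partial_{j'})=0,\\
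R'[v](\partial_i,X,Y,Z)&=-\tfrac12\big((\nabla_Y\partial_iv)(X,Z)-(\nabla_Z\partial_iv)(X,Y)\big).
\end{split}
\ee
We will use repeatedly that $\Rm$ and its covariant derivatives vanish as soon as one argument is tangent to $\R^k$.

Fix a point $z_0=(x_0,0)$. Say that $v$ is \emph{generating} if the two-forms $R'[v](\partial_i,X)$ at $z_0$ generate the Lie algebra $\mathfrak{so}(D)$.

\begin{lem}\label{hol}
a) Let $v=w(y)e(x)$, where $dw(0)=0$ and both $\Hess\,w(0)$ and $e(x_0)$ are invertible. Then $v$ is generating.

b) Let $v$ be generating and $g_\epsilon=g_0+\epsilon v+o(\epsilon)$ in $C^2$ near $z_0$. For small $\epsilon\neq0$, the metric $g_\epsilon$ and all metrics $C^2$-close to it have holonomy algebra $\mathfrak{so}(D)$.
\end{lem}

\begin{proof}
a) By \eqref{dR} the two-forms in question span $\R^k\wedge T_{x_0}N$, which generates $\mathfrak{so}(D)$.

b) The endomorphisms $\epsilon^{-1}R^{g_\epsilon}(\partial_i,X)$ lie in the holonomy algebra and converge to $R'[v](\partial_i,X)$. Finitely many iterated brackets of the limits form a basis of $\mathfrak{so}(D)$, and linear independence is an open condition.
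\end{proof}

Now we invert $\widetilde P$. Let $k\ge3$ and
\[
p=\frac{2k}{k-2},\qquad q=\frac{2k}{k+2}.
\]
The uniform Sobolev inequality of \cite{KRS} states that
\be\label{KRS}
\|\phi\|_{L^p(\R^k)}\le C_k\|(\Delta+\zeta)\phi\|_{L^q(\R^k)}
\ee
for all Schwartz functions $\phi$ and all $\zeta\in\mathbb C$, with $C_k$ independent of $\zeta$.

For $c\in\mathbb Z^k$ let $E_c=N\times(c+[0,1]^k)$, and put
\[
\|h\|_{s,t}=\Big(\sum_c\|h\|_{H^s(E_c)}^t\Big)^{1/t}.
\]
Fix an integer $s>D/2+2$. Let $\cX$ and $\cY$ be the Banach spaces of symmetric tensors with norms $\|\cdot\|_{s+2,p}$ and $\|\cdot\|_{s,q}$. By bounded geometry $H^s(E_c)$ is an algebra, and every $h\in\cX$ tends to zero in $C^2$ at infinity. Summing interior elliptic estimates over unit balls gives
\be\label{ell}
\|h\|_{s+2,p}\le C\big(\|\widetilde Ph\|_{s,p}+\|h\|_{L^p(\R^k;\cH)}\big).
\ee
Here we used $\|h\|_{0,p}\le\|h\|_{L^p(\R^k;\cH)}$, which holds since $p\ge2$.

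\begin{prop}\label{inverse}
There is a bounded linear map $S:\cY\to\cX$ with $\widetilde PSF=F$. It commutes with the isometries of $N$ and does not depend on $s$.
\end{prop}

\begin{proof}
By the spectral theorem we may identify the complexification of $\cH$ with a space $L^2(\Omega)$ on which $A$ is multiplication by a real function $\alpha$. Let $F\in L^2(\R^k;\cH)\cap L^q(\R^k;\cH)$, $\epsilon>0$ and $h_\epsilon=(\widetilde P+i\epsilon)^{-1}F$. For almost every $\omega\in\Omega$,
\[
h_\epsilon(\cdot,\omega)=(-\Delta_y+\alpha(\omega)+i\epsilon)^{-1}F(\cdot,\omega).
\]
Since $q\le2\le p$, Minkowski's inequality and \eqref{KRS} give
\[
\|h_\epsilon\|_{L^p_yL^2_\omega}\le\|h_\epsilon\|_{L^2_\omega L^p_y}\le C_k\|F\|_{L^2_\omega L^q_y}\le C_k\|F\|_{L^q_yL^2_\omega}.
\]
So the operators $(\widetilde P+i\epsilon)^{-1}$ are uniformly bounded from $L^q(\R^k;\cH)$ to $L^p(\R^k;\cH)$. The first space is separable and the second is reflexive. Hence these operators converge in the weak operator topology along some sequence $\epsilon\to0$. Let $S$ be the real part of the limit. Then $\widetilde PSF=F$ in the sense of distributions, and $S$ commutes with the isometries of $N$.

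Finally, $\|F\|_{L^q(\R^k;\cH)}\le\|F\|_{s,q}$ because $q\le2$, and $\|F\|_{s,p}\le\|F\|_{s,q}$ because $q\le p$. So \eqref{ell} shows that $S$ maps $\cY$ boundedly into $\cX$.
\end{proof}

\section{Infinite Dimensional Families}\label{families}

We keep the notation of Section~\ref{formula} and assume $k\ge6$. Let
\[
\cK=\{v\in\cX:\ v\text{ is tangential and }\widetilde Pv=0\}.
\]
By \eqref{ell} this space does not depend on $s$.

\begin{prop}\label{exist}
There is a smooth map $v\mapsto h(v)$ from a neighborhood of $0$ in $\cK$ to $\cX$, with $h(v)=v+O(\|v\|^2)$, such that $g_v=g_0+h(v)$ is complete, Ricci flat and asymptotic to $g_0$. Every isometry of $N$ that preserves $v$ preserves $g_v$.
\end{prop}

\begin{proof}
Each term of \eqref{Q} is a product of two of $h,\nabla h,\nabla^2h$ with a power series in $h$ and bounded coefficients. So $\|Q(h)\|_{H^s(E_c)}\le C\|h\|^2_{H^{s+2}(E_c)}$ for small $h$. The condition $k\ge6$ says exactly that $p/2\le q$, and therefore
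\[
\|Q(h)\|_{s,q}\le\|Q(h)\|_{s,p/2}\le C\|h\|_{s+2,p}^2 .
\]
The same estimate applies term by term to the power series of $Q$. Thus $Q$ is an analytic map from a ball in $\cX$ to $\cY$ that vanishes to second order at $0$. By the implicit function theorem the equation
\[
h=v+SQ(h)
\]
has a unique small solution $h(v)$, which depends smoothly on $v$. Uniqueness gives the statement about isometries.

The solution satisfies $\widetilde Ph=Q(h)$, so it is smooth by elliptic regularity. It is uniformly small, so $g_v$ is complete. Since $|W|\le C|\nabla h|\to0$ at infinity, \eqref{gauge} and Lemma~\ref{W} show that $g_v$ is Ricci flat.
\end{proof}

By uniqueness, increasing $s$ only shrinks the neighborhood. So near $v=0$ we may assume that $g_v$ depends smoothly on $v$ in any given $C^j$ norm.

Instability supplies the elements of $\cK$. Let $w_0$ be the radial solution of $\Delta w_0+w_0=0$ on $\R^k$ with $w_0(0)=1$. It is given by a Bessel function and satisfies $|w_0(\rho)|\le C(1+\rho)^{-(k-1)/2}$. Suppose $\psi$ lies in the spectral subspace of $P$ for $(-\infty,-\delta]$, with $\delta>0$. Define
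\be\label{wave}
v_\psi(y)=w_0\big(|y|\sqrt{-P}\,\big)\psi .
\ee
Then $v_\psi(0)=\psi$, $\Delta_yv_\psi=Pv_\psi$ and $\|v_\psi(y)\|_{\cH}\le C(1+|y|)^{-(k-1)/2}$. Since $p(k-1)/2>k$, estimate \eqref{ell} shows that $v_\psi\in\cK$. Its translates in $y$ also lie in $\cK$. If $\psi\ne0$, any finite number of sufficiently separated translates are linearly independent, because $v_\psi$ decays.

\begin{Remark}
If $N$ is not unstable then $\cK=0$, since $\|v(y)\|_{\cH}^2$ is subharmonic in $y$ and tends to zero.
\end{Remark}

Next we show that homotheties account for only boundedly many parameters. Put $b=1+D(D+1)/2$.

\begin{prop}\label{distinct}
Let $\mathcal V\subset\cK$ be a subspace of finite dimension $R>2\nu+b$. There is a neighborhood $U_0$ of $0$ in $\mathcal V$ such that every nonempty open set $U\subset U_0$ contains an affine $\nu$-ball on which the metrics $g_v$ are pairwise nonhomothetic.
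\end{prop}

\begin{proof}
For a metric $g$ and a $g$-orthonormal frame $\mathsf e$ at a point, let $J(g,\mathsf e)$ be the list of components in $\mathsf e$ of the curvature and its first $j$ covariant derivatives. Choose a $g_0$-orthonormal frame at $z_0$ adapted to the product, and let $\mathsf e_v$ be its Gram--Schmidt orthonormalization for $g_v$. We claim that, for large $j$, the map $v\mapsto J(g_v,\mathsf e_v)$ is an immersion at $0\in\mathcal V$.

Consider the components of the derivatives of curvature whose four curvature arguments are $(\partial_i,X,\partial_{i'},Y)$. Varying the frame or the connection changes only one of these four arguments in each term. At least one argument tangent to $\R^k$ remains, so those terms vanish at $g_0$. By \eqref{dR}, the first variations of these components are the components at $z_0$ of the covariant derivatives of $-\frac12\partial_i\partial_{i'}v$. Suppose they vanish to all orders. As $\widetilde P(\partial_i\partial_{i'}v)=0$, unique continuation gives $\partial_i\partial_{i'}v=0$. Since $v$ decays, $v=0$. The space $\mathcal V$ is finite dimensional, so some finite $j$ suffices, and the claim follows.

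Choose $U_0$ on which this map is a bi-Lipschitz embedding. Let $\mathcal P\subset U_0\times U_0$ be the set of pairs $(v,v')$ with $g_v$ homothetic to $g_{v'}$. For such a pair, $J(g_{v'},\mathsf e_{v'})=J(\sigma g_v,\mathsf e)$ for some $\sigma>0$ and some orthonormal frame $\mathsf e$ of $\sigma g_v$. The triples $(v,\sigma,\mathsf e)$ form a manifold of dimension $R+b$, on which $J$ is locally Lipschitz. Hence $\mathcal P$ has Hausdorff dimension at most $R+b$.

Let $\mathcal F$ be the open set of affine maps $\phi:\R^\nu\to\mathcal V$ that take the closed unit ball into $U$. The map $(\phi,t,t')\mapsto(\phi(t),\phi(t'))$ is a submersion where $t\ne t'$. There the preimage of $\mathcal P$ has Hausdorff dimension at most
\[
\dim\mathcal F+2\nu-2R+(R+b)<\dim\mathcal F .
\]
So its projection to $\mathcal F$ omits some $\phi$, and this $\phi$ gives the required ball.
\end{proof}

\noindent{\em Proof of Theorem~\ref{main}.} Since $N$ is unstable, there is a nonzero $\psi$ as in \eqref{wave}, so $\cK$ is infinite dimensional. Apply Propositions~\ref{exist} and~\ref{distinct}.
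\qed
\medskip

\noindent{\em Proof of Theorem~\ref{QE} and Theorem~\ref{EVG} a).} Take $N=N_{l,m}$ as in Lemma~\ref{unstable}, and let $e$ be the eigentensor of Corollary~\ref{spec}. Choose $x_0$ with $r(x_0)=0$. Then $v_e=w_0(\kappa|y|)e$ is generating by Lemma~\ref{hol} a).

Let $\mathcal V$ be spanned by $v_e$ and enough of its translates. All of these are $G$-invariant, so for small $v\in\mathcal V$ the metric $g_v$ is a warped product over $\R^{l+1+k}$. By Lemma~\ref{hol} b) it has holonomy $SO(D)$ for $v$ in a neighborhood $U$ of $\epsilon v_e$, when $\epsilon\neq0$ is small. Now apply Proposition~\ref{distinct} to $U$.

For Theorem~\ref{QE} take $l=1$ and $k=n-2$. For Theorem~\ref{EVG} a) take $l=m=2$ and $k=D-5$.
\qed
\medskip

\noindent{\em Proof of Theorem~\ref{EVG} b).} Let $N=N_1\times N_2$, where $N_1$ and $N_2$ are copies of $N_{2,2}$ with eigentensors $e_1$ and $e_2$. Let $k=D-10$. Then $e=e_1+e_2$ satisfies $Pe=-\kappa^2e$, and $v_e$ is generating at a point where both radial coordinates vanish.

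We first describe the Lie algebra $\mathfrak g$ of Killing fields of $g_0$. The factors $N_i$ have no Euclidean de Rham factor, since their curvature is nonzero and tends to zero. So every $\xi\in\mathfrak g$ is a sum $\xi_1+\xi_2+\xi_y$ of Killing fields of $N_1$, $N_2$ and $\R^k$. The field $\xi_i$ preserves the nonconstant analytic function $|\Rm|^2(r)$, and hence preserves $r$. It is therefore induced by a Killing field of $S^2\times S^2$, and so lies in the Lie algebra of $G$. In particular $\xi_i$ preserves $e_i$. For $v\in\cK$ define a linear map on $\mathfrak g$ by
\[
B_v\xi=\big(\partial_i\partial_j(L_\xi v)\big)_{i,j}.
\]

\emph{Step 1. For each $\xi\ne0$ the tensors $B_v\xi$, $v\in\cK$, span an infinite dimensional space.} Taking second derivatives in $y$ is injective on tensors that decay as $|y|\to\infty$. So it suffices to find arbitrarily many linearly independent decaying tensors $L_\xi v$.

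Suppose $\xi_y\ne0$. Put $w(y)=w_0(\kappa|y|)$ and $v=w(y-c)e$. Since $\xi_y-\xi_y(c)$ is a rotation about $c$, we have $L_\xi v=(\partial_{\xi_y(c)}w)(y-c)\,e$. Take widely separated points $c$ with $\xi_y(c)\ne0$.

Suppose $\xi_y=0$ and, say, $\xi_2\ne0$. Let $\Pi$ be the spectral projection onto $[0,\kappa^2/2]$ of $\nabla^*\nabla$ acting on functions on $N_2$. Some element $\gamma$ of the flow of $\xi_2$ acts nontrivially on the asymptotic cone. Choose a bump function on the cone whose support is disjoint from its image under $\gamma$. Dilating it, we obtain functions $\beta$ on $N_2$ with the same property, with $\|\beta\|_{L^2}=1$ and with $\|\nabla\beta\|_{L^2}$ arbitrarily small. Since
\[
\|\beta-\Pi\beta\|_{L^2}^2\le2\kappa^{-2}\|\nabla\beta\|_{L^2}^2,
\]
we can arrange that $\phi=\Pi\beta$ is not $\gamma$-invariant. The tensor $\psi=\phi\,e_1$ lies in the spectral subspace of $P$ for $[-\kappa^2,-\kappa^2/2]$, and $L_\xi\psi=(\xi_2\phi)e_1\ne0$. Take widely separated translates of $v_\psi$.

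\emph{Step 2. There is a generating $v\in\cK$ for which $B_v$ is injective.} Choose $v$ so that $B_v$ has the largest possible rank. If $B_v\xi=0$ with $\xi\ne0$, Step 1 gives $v'$ such that $B_{v'}\xi$ is not in the image of $B_v$. Then $B_{v+tv'}$ has larger rank for small $t\ne0$, a contradiction. So $B_v$ is injective. On the span of $v$ and $v_e$, each of the two required properties holds outside a proper algebraic subset. Hence some element has both.

\emph{Step 3. For this $v$ and small $\epsilon\ne0$, the metric $g_{\epsilon v}$ has no nonzero Killing field.} Otherwise there are Killing fields $\xi_\epsilon$ for a sequence $\epsilon\to0$. Normalize their $1$-jets at $z_0$. By the ordinary differential equations that Killing fields satisfy along curves, a subsequence converges locally in $C^1$ to a nonzero $\xi\in\mathfrak g$. Write the curvature tensor of $g_{\epsilon v}$ as $\Rm+\epsilon T_\epsilon$, so that $T_\epsilon\to R'[v]$ locally in $C^1$. Then
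\[
L_{\xi_\epsilon}\Rm+\epsilon L_{\xi_\epsilon}T_\epsilon=0 .
\]
The first term vanishes on $(\partial_i,X,\partial_j,Y)$, since each term in its expansion keeps an argument tangent to $\R^k$. In the limit $L_\xi R'[v]=R'[L_\xi v]$ vanishes on these arguments. The tensor $L_\xi v$ is tangential, so \eqref{dR} gives $B_v\xi=0$. This contradicts Step 2.

The compactness argument in Step 3 also shows that having no Killing field is an open condition on the parameter. So, by Lemma~\ref{hol} b), all metrics with parameter near $\epsilon v$ have holonomy $SO(D)$ and no Killing field. Apply Proposition~\ref{distinct} to a large subspace $\mathcal V$ containing $v$.
\qed

\section{Three Dimensional Quasi-Einstein Metrics}\label{three}

Now take $N=N_{1,m}$ and $k=1$. The solutions of the Helmholtz equation no longer decay, so we look for metrics of period $2\pi/t$ in $y$ and treat $t$ as a parameter. Put $z=ty\in S^1=\R/2\pi\mathbb Z$, keeping $dy$ as the unit covector. Then $\widetilde Ph=Q(h)$ becomes an equation on $N\times S^1$,
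\be\label{per}
\widetilde P_th-Q_t(h)=0,\qquad\widetilde P_t=A-t^2\partial_z^2,
\ee
where $Q_t$ is polynomial in $t$. In this section all tensors are invariant under $G$ and under the reflection $y\mapsto-y$, and norms are taken with $t=1$.

With $\gamma=(m-1)/2$ we have $\Delta u^{-\gamma}\le-\gamma^2u^{-\gamma-2}$. Together with Kato's inequality this gives the Hardy inequality
\be\label{hardy}
\gamma\,\|h/u\|_{L^2}\le\|\nabla h\|_{L^2}.
\ee
Let $\cE$ be the completion of the compactly supported tensors in the norm $\|\nabla h\|_{L^2}$. Fix an integer $s>(m+3)/2+2$ and put
\[
\cX_1=\{h\in\cE:\nabla h\in H^{s+1}\},\qquad\cY_1=H^s\cap\cE^* .
\]
By \eqref{hardy}, $\|F\|_{\cE^*}\le C\|uF\|_{L^2}$.

A unit ball $B$ at large radius $u$ has at least $cu^m$ disjoint images under $G$. Since $m\ge2$, invariance and \eqref{hardy} give
\be\label{local}
\|h\|_{L^2(B)}\le C\|h\|_{\cE}
\ee
for all unit balls $B$, and the left side tends to zero as $B$ goes to infinity. Hence the elements of $\cX_1$ are uniformly locally in $H^{s+2}$ and tend to zero in $C^2$ at infinity.

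\begin{lem}\label{fred}
For $t>0$ the operator $\widetilde P_t:\cX_1\to\cY_1$ is Fredholm of index zero. The map $(t,h)\mapsto Q_t(h)\in\cY_1$ is smooth for small $h\in\cX_1$ and vanishes to second order in $h$.
\end{lem}

\begin{proof}
Without its curvature term, $\widetilde P_t$ is an isomorphism $\cE\to\cE^*$ by the Lax--Milgram theorem. If the image of $h$ is $F\in H^s$, then $\nabla h\in L^2$ solves a uniformly elliptic equation with right side $\nabla F+\Rm*\nabla h+\nabla\Rm*h$. By \eqref{hardy}, the decay of curvature and elliptic regularity, $\nabla h\in H^{s+1}$. So this operator is an isomorphism $\cX_1\to\cY_1$. The curvature and its derivatives are $O(u^{-m-1})$ with $m+1>2$. Hence $h\mapsto\mathring Rh$ is compact from $\cX_1$ to $\cY_1$, by \eqref{hardy} and Rellich's theorem.

Each of the three terms in \eqref{Q} is bounded in $H^s$ by $C\|h\|_{\cX_1}^2$. We check the same in $\cE^*$. The first term is the divergence of a tensor whose $L^2$ norm has this bound. For the second, cover by unit balls with bounded overlap and use \eqref{local} for the test tensor, together with
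\[
\sum_B\|\nabla h*\nabla h\|_{L^2(B)}\le C\sum_B\|\nabla h\|^2_{H^s(B)}\le C\|h\|_{\cX_1}^2 .
\]
For the third, $\|u\,\Rm*h*h\|_{L^2}\le C\|h\|_{L^\infty}\|h/u\|_{L^2}$. These estimates apply term by term to the power series of $Q_t$, which gives smoothness.
\end{proof}

\noindent{\em Proof of Theorem~\ref{dim3}.} Let $\kappa$ and $e$ be as in Corollary~\ref{spec}. We claim that the kernel of $\widetilde P_\kappa$ in $\cX_1$ is spanned by $h_*=e\cos z$. Expand an element of the kernel in a Fourier series in $z$.

For $j\ne0$ the $j$-th coefficient lies in $L^2(N)$ and is an eigensection of $A$ with eigenvalue $-j^2\kappa^2$. The operator $\nabla^*\nabla$ is nonnegative, and $-\kappa^2$ is the lowest eigenvalue of $P$ on invariant tensors. So the coefficient vanishes unless $|j|=1$, and then it is a multiple of $e$. The reflection symmetry selects $\cos z$.

The coefficient with $j=0$ is annihilated by $A$ and tends to zero together with its derivative. Its scalar and one-form parts vanish by the maximum principle. Its tangential part vanishes by Corollary~\ref{spec} b). This proves the claim.

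By Lemma~\ref{fred} the range of $\widetilde P_\kappa$ has codimension one, and it is $L^2$-orthogonal to $h_*$. So it does not contain $\partial_t\widetilde P_t|_{t=\kappa}h_*=2\kappa h_*$. These are the hypotheses of the Crandall--Rabinowitz theorem \cite{CR}. It gives a continuous curve of solutions $(t(\epsilon),h_\epsilon)$ of \eqref{per} with $t(0)=\kappa$ and $h_\epsilon=\epsilon h_*+o(\epsilon)$ in $\cX_1$. The corresponding metrics on $N\times S^1$ are smooth and complete, and they are Ricci flat by \eqref{gauge} and Lemma~\ref{W}.

Lift them to $N\times\R=\R^3\times S^m$. They are $O(m+1)$-invariant, so they are warped products over complete steady quasi-Einstein metrics on $\R^3$, which are $O(2)$-invariant and periodic. On compact sets they equal
\[
g_0+\epsilon\cos(\kappa y)\,e+o(\epsilon)
\]
in $C^2$, and $e$ is invertible at $r=0$. So for small $\epsilon\ne0$ the warping function is not constant on the axis $r=0$, and the holonomy is $SO(m+3)$ by Lemma~\ref{hol}.
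\qed

\begin{Remark}
These triples do not split off a line, because the warped product is irreducible. They are not rotationally symmetric about a point. Indeed \eqref{sol-u} gives $\Delta u^m>0$, so a radial $u$ would have a unique minimum, which periodicity excludes. The Killing field $\partial_\tau$ is hypersurface orthogonal by $O(2)$-invariance. Changing the sign of $d\tau^2$ therefore gives static vacuum spacetimes of dimension $m+3$ with horizon $S^m\times S^1$, in which the radius of $S^m$ varies along the circle.
\end{Remark}

\end{document}
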